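\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{C}P}
\def\SO{\operatorname{SO}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\fa{\mathfrak{a}}
\def\cN{\mathcal{N}}
\def\cD{\mathcal{D}}

\begin{document}

\title{On special Lagrangian cones of Cartan type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-flat special Lagrangian cone in $\C^5$ which is the graph of a Lipschitz map over $\R^5$. Equivalently, the special Lagrangian equation in dimension five has a homogeneous solution of degree two which is not a quadratic form. It follows that, in every dimension $n\geq5$, solutions with bounded Hessian need not be twice differentiable. The cone is the lift of an arc from a two-dimensional symplectic quotient by the non-abelian group $\SO(3)$, in the spirit of Brendel--Piccirilli's treatment of Oakley--Usher Lagrangians.
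\end{abstract}

\maketitle

\section{Introduction}

Regularity is a basic issue in special Lagrangian geometry. By Harvey--Lawson \cite{HL82}, the gradient graph $\Gamma_u=\{X+i\nabla u(X)\}\subset\C^n$ minimizes volume if $u$ solves the \emph{special Lagrangian equation}
\begin{equation}\label{eq:SL}
\sum_{k=1}^n\arctan\mu_k=\Theta,
\end{equation}
where the $\mu_k$ are the eigenvalues of $D^2u$ and the phase $\Theta$ is constant. For $|\Theta|\geq(n-2)\pi/2$ there are interior Hessian estimates, see Wang--Yuan \cite{WY14}. For smaller phases, singular solutions were found by Nadirashvili--Vl\u{a}du\c{t} \cite{NV10}, Wang--Yuan \cite{WY13} and Mooney--Savin \cite{MS24}. All of these have unbounded second derivatives.

Here we study solutions with bounded Hessian, for which $\Gamma_u$ is a Lipschitz graph. Their singularities are modelled on solutions which are homogeneous of degree two. This leads to a long-standing question, discussed in Yuan's survey \cite{Yua20}: \emph{is every homogeneous solution of \eqref{eq:SL} of degree two, smooth away from the origin, a quadratic form?} The answer is yes for $n\leq3$, see \cite{Yua01,HNY03}, and for $n=4$ by Nadirashvili--Vl\u{a}du\c{t} \cite{NV13}. To our knowledge it has remained open for $n\geq5$. For the minimal surface system, non-flat Lipschitz cones go back to Lawson--Osserman \cite{LO77}, but their examples are not Lagrangian.

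\subsection{New special Lagrangian cones}
The answer is no in the first undecided dimension.

\begin{TheoremA}\label{thm:A}
There is a function $u\colon\R^5\to\R$ which is
\begin{itemize}
\item positively homogeneous of degree two, odd, and not identically zero;
\item real-analytic on $\R^5\setminus\{0\}$, where it solves \eqref{eq:SL} with $\Theta=0$.
\end{itemize}
In particular, $\nabla u$ is Lipschitz but not differentiable at the origin, and $\Gamma_u\subset\C^5$ is a non-flat special Lagrangian cone with an isolated singularity.
\end{TheoremA}

The second theorem concerns other dimensions and phases.

\begin{TheoremA}\label{thm:B}
There is $\delta_0>0$ such that the following holds for all $n\geq5$ and $|\Theta|<(n-5)\pi/2+\delta_0$. Equation \eqref{eq:SL} has a viscosity solution on $\R^n$ which is homogeneous of degree two, has Lipschitz gradient, and fails to be twice differentiable exactly along a subspace of codimension five. For $n=5$, it is the unique solution of a Dirichlet problem on the unit ball with real-analytic boundary values.
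\end{TheoremA}

A special Lagrangian cone in $\C^3$ whose link is a two-sphere is a plane \cite{Has04}. This rigidity also fails in dimension five.

\begin{corollary*}
The round sphere $S^9\subset\C^5$ contains an embedded minimal Legendrian $S^4$ which is not totally geodesic.
\end{corollary*}

\begin{proof}
Take the link of the cone $\Gamma_u$ in Theorem~\ref{thm:A}. It is minimal and Legendrian because $\Gamma_u$ is minimal and Lagrangian. The map $z\mapsto\re z/|\re z|$ is a diffeomorphism from the link to $S^4$. If the link were totally geodesic, then $\Gamma_u$ would be a linear subspace.
\end{proof}

\subsection{Construction}
Brendel--Piccirilli \cite{BP26} reduce by a non-abelian group at the singular level zero, obtain a surface with distinguished points, and lift curves from it. Placing a curve differently with respect to these points produces a new counterpart of a known Lagrangian. We apply this idea to the flat subspace $\R^5\subset\C^5$.

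Let $\SO(3)$ act on $\C^5$ by conjugation of traceless symmetric matrices. The reduced space of $\CP^4$ is $\CP^1/S_3$. In a suitable coordinate $w$ on $\CP^1$, the orbits collapse over the three points $w^3=1$, and $w=0,\infty$ are orbifold points. The subspace $\R^5$ corresponds to the arc of the unit circle from $1$ to $e^{2\pi i/3}$. We look for a second special Lagrangian arc with the same endpoints.

Such arcs solve an ordinary differential equation, and we shoot from $w=1$. One solution is explicit: the meridian running into $w=\infty$. Our arc starts on the far side of this meridian. The main difficulty is to keep its lift a graph over $\R^5$. This restricts the shooting angle, and we need a quantitative comparison to show that the remaining range is large enough.

\subsection{Relation to earlier work}
The ingredients of the ansatz are known. Nadirashvili--Tkachev--Vl\u{a}du\c{t} \cite{NTV12} used the same $\SO(3)$-action to show that Cartan's cubic divided by $|X|$ solves a uniformly elliptic Hessian equation, different from \eqref{eq:SL}. Shooting between singular orbits is the method of Hsiang's solution of the spherical Bernstein problem \cite{Hsi83}. Special Lagrangian cones of cohomogeneity one were constructed by Joyce \cite{Joy02} and Haskins--Kapouleas \cite{HK12}, among others. The new part of this paper is the existence proof for an arc whose lift is a graph. It uses no numerical integration.

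\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects facts on Lagrangian graphs and singular initial value problems. Section~\ref{sec:construction} carries out the reduction and sets up the shooting problem. Section~\ref{sec:comparison} contains the two comparison arguments and the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection*{Notation and conventions}
The function $\arctan$ takes values in $(-\pi/2,\pi/2)$. We write $\Theta(u)$ for the left-hand side of \eqref{eq:SL}. A prime denotes differentiation with respect to the angle $\theta$ introduced in \S\ref{ssec:reduction}.

\section{Analytic preliminaries}\label{sec:prelim}

\subsection{Rotating Lagrangian graphs}
The following change of phase is standard, see \cite{Yua20}.

\begin{lemma}\label{lem:rotation}
Let $u\colon\R^n\to\R$ be homogeneous of degree two and real-analytic away from $0$, with $\|D^2u\|\leq\Lambda$. If $|\varphi|<\arctan(1/\Lambda)$, then $e^{i\varphi}\Gamma_u=\Gamma_{u_\varphi}$ for a function $u_\varphi$ which is again homogeneous of degree two and real-analytic away from $0$. At corresponding points, $\Theta(u_\varphi)=\Theta(u)+n\varphi$.
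\end{lemma}

\begin{proof}
The map $X\mapsto X\cos\varphi-\nabla u(X)\sin\varphi$ is the gradient of a uniformly convex $C^{1,1}$ function. It is therefore a bi-Lipschitz homeomorphism, homogeneous of degree one, and an analytic diffeomorphism away from $0$. Thus $e^{i\varphi}\Gamma_u$ is the graph of a homogeneous map $f$. The graph is Lagrangian, so $f=\nabla u_\varphi$ with $u_\varphi(X)=\frac12\langle X,f(X)\rangle$. Each angle $\arctan\mu_k$ increases by $\varphi$.
\end{proof}

\subsection{Singular initial value problems}
We use a classical result of Briot--Bouquet, with a parameter.

\begin{lemma}\label{lem:BB}
Let $F(\xi,\mathbf v)$ and $\mathbf v_0(\alpha)$ be real-analytic with values in $\R^2$, and let $F(0,\mathbf v_0(\alpha))=0$. Suppose that no eigenvalue of $\partial_{\mathbf v}F(0,\mathbf v_0(\alpha))$ is a positive integer. Then
\[
\xi\,\partial_\xi\mathbf v=F(\xi,\mathbf v),\qquad \mathbf v(0)=\mathbf v_0(\alpha)
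\]
has a unique solution which is analytic near $\xi=0$. It depends analytically on $\alpha$.
\end{lemma}

\begin{proof}
Fix $\alpha_0$ and put $M=\partial_{\mathbf v}F(0,\mathbf v_0(\alpha_0))$. Consider the Banach space of power series $b(\zeta)$ with absolutely summable coefficients and no constant term. On this space, $\zeta\partial_\zeta-M$ has a bounded inverse $L$. For $b(\zeta)=\mathbf v(\rho\zeta)-\mathbf v_0(\alpha)$, the equation reads
\[
b=L\big(F(\rho\zeta,\mathbf v_0(\alpha)+b)-Mb\big).
\]
The right-hand side is analytic near $(b,\rho,\alpha)=(0,0,\alpha_0)$. It vanishes there, as does its $b$-derivative. The implicit function theorem gives existence and analytic dependence. Uniqueness holds because the equation determines the Taylor coefficients recursively.
\end{proof}

\subsection{Two inequalities}
Comparing factors in the product formulas for sine and cosine gives
\begin{equation}\label{eq:trig}
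\cos\varphi\leq1-\frac{4\varphi^2}{\pi^2},\qquad
\tan\varphi\leq\frac{\varphi}{1-4\varphi^2/\pi^2}
\qquad(0\leq\varphi<\pi/2).
\end{equation}
The second inequality is known as the Becker--Stark inequality.

\section{Construction}\label{sec:construction}

\subsection{Invariant graphs and symplectic reduction}\label{ssec:reduction}
Identify $\R^5$ with the space of traceless symmetric $3\times3$ matrices, with $|X|^2=\operatorname{tr}X^2$. Conjugation by $\SO(3)$ is a Hamiltonian action on $\C^5$. Up to a constant factor, its moment map is $X_1+iX_2\mapsto[X_1,X_2]$. Let $\fa\subset\R^5$ be the plane of diagonal matrices. Commuting symmetric matrices can be diagonalized simultaneously, so the zero level is $\SO(3)\cdot\fa_\C$ and the reduced space is $\fa_\C/S_3$.

If $u$ is $\SO(3)$-invariant, then $\nabla u$ is equivariant and maps $\fa$ to $\fa$. Hence $\Gamma_u$ lies in the zero level and is the lift of the gradient graph of $u|_\fa$. We use polar coordinates on $\fa$, in which the diagonal entries are
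\[
d_j=\sqrt{2/3}\;r\cos(\theta+2\pi j/3),\qquad j=0,1,2.
\]
Then $3\sqrt6\det X=r^3\cos3\theta$, and every orbit meets the sector $0\leq\theta\leq\pi/3$. Write
\[
u|_\fa=\tfrac12r^2s(\theta),\qquad y=-\tfrac12s',
\]
so that $\nabla u=r(se_r-ye_\theta)$. For $0<\theta<\pi/3$ we put
\begin{equation}\label{eq:E}
c_j=\cot(\theta+j\pi/3),\qquad\lambda_j=s-yc_j,\qquad
E=\arctan s+\sum_{j=0}^2\arctan\lambda_j.
\end{equation}
We regard $E$ as a real-valued function of $(\theta,s,y)$. We also abbreviate
\[
\sigma=s^2,\quad Y=y^2,\quad c=\cot3\theta,\quad A=1+is,\quad K=1+\frac{Y}{1+\sigma}.
\]

\begin{proposition}\label{prop:ODE}
On $0<\theta<\pi/3$, we have $\Theta(u)=0$ if and only if $|E|<\pi/2$ and
\begin{equation}\label{eq:ODE}
s'=-2y,\qquad y'=K\tan E+(2-K)s.
\end{equation}
\end{proposition}

\begin{proof}
Let $\nabla u(X)$ have diagonal entries $p_j$. Differentiating the equivariance of $\nabla u$ shows that the off-diagonal direction $(j,k)$ is an eigenvector of $D^2u$ with eigenvalue $(p_j-p_k)/(d_j-d_k)$. Up to sign, the three differences $d_j-d_k$ are the functions $\sqrt2\,r\sin(\theta+l\pi/3)$, $l=0,1,2$. Thus these three eigenvalues are $\lambda_0,\lambda_1,\lambda_2$.

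On $\fa$, the Hessian in the basis $e_r,e_\theta$ is
\[
B=\begin{pmatrix}s&-y\\-y&s-y'\end{pmatrix},\qquad
\det(1+iB)=A\Big(K+i\big((2-K)s-y'\big)\Big).
\]
Taking arguments, which are continuous in $(s,y,y')$ and vanish at the origin, gives
\[
\Theta(u)=E+\arctan\frac{(2-K)s-y'}{K}.
\]
The claim follows.
\end{proof}

\subsection{The reduced equation}
We also need a polynomial form of \eqref{eq:ODE}. The $c_j$ are the roots of $k^3-3ck^2-3k+c$, whence
\[
P:=\prod_{j=0}^2(1+i\lambda_j)=A^3+3YA-icy(3A^2+Y).
\]
We have $AP=|AP|e^{iE}$ and $A+Y/A=K+i(2-K)s$. Therefore the second equation in \eqref{eq:ODE} is $y'=\cN/\cD$, where
\begin{equation}\label{eq:ND}
\begin{split}
\cN&=\im\big((A^2+Y)P\big)=sN_0-cyN_1,\\
\cD&=\re(AP)=D_0+scyD_1,
\end{split}
\end{equation}
and
\begin{align*}
N_0&=5-10\sigma+\sigma^2+4Y(3-\sigma)+3Y^2,&D_0&=1-6\sigma+\sigma^2+3Y(1-\sigma),\\
N_1&=3-18\sigma+3\sigma^2+4Y(1-\sigma)+Y^2,&D_1&=9-3\sigma+Y.
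\end{align*}
Note that $\cD=|AP|\cos E$ is positive along solutions. The following sign will keep our Lagrangians graphical.

\begin{lemma}\label{lem:Ey}
If $0<\theta\leq\pi/6$ and $s,y>0$, then $\partial_yE<0$.
\end{lemma}

\begin{proof}
We have $|P|^2\partial_yE=\im(\overline P\,\partial_yP)$ and $\partial_yP=6yA-3ic(A^2+Y)$. Expanding gives
\[
-|P|^2\partial_yE=3c(1+\sigma-Y)^2+12sy\big(1+s^2-s(cy)+(cy)^2\big).
\]
The first term is non-negative because $c\geq0$. The second is positive.
\end{proof}

\subsection{Shooting from a singular orbit}
At $\theta=0$ the orbit collapses to a projective plane. To obtain solutions which are smooth there, we use the variable $x=\cos3\theta$ and put $g=\frac32\,ds/dx$. Then $y=g\sin3\theta$, so $Y=(1-x^2)g^2$ and $cy=xg$. The system becomes
\begin{equation}\label{eq:x}
\frac{ds}{dx}=\frac23g,\qquad3(1-x^2)\frac{dg}{dx}=3xg-\frac{\cN}{\cD},
\end{equation}
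where $\cN$ and $\cD$ are polynomials in $(x,s,g)$.

\begin{proposition}\label{prop:local}
For each $\alpha\in(0,\pi/3)$, there is a unique solution of \eqref{eq:x} which is analytic near $x=1$ and satisfies
\begin{equation}\label{eq:initial}
s=\tan\alpha,\qquad3g=\tan\alpha+\tan\tfrac{3\alpha}{2}\qquad\text{at }x=1.
\end{equation}
It depends analytically on $\alpha$. For small $\theta>0$ it satisfies $y>0$ and $|E|<\pi/2$.
\end{proposition}

\begin{proof}
With $\xi=1-x$, the system is
\[
\xi\,\partial_\xi s=-\tfrac23\xi g,\qquad
\xi\,\partial_\xi g=\frac{\cN/\cD-3xg}{3(1+x)}.
\]
At $x=1$ we have $E=3\arctan s+\arctan(s-3g)$ and $\cN/\cD=\tan E+s$. For the values \eqref{eq:initial}, this gives $E=3\alpha/2<\pi/2$, $\cD>0$, $\cN/\cD=3g$ and $\partial_g(\cN/\cD)=-3$. Hence the right-hand sides vanish at the initial point, and their Jacobian in $(s,g)$ has eigenvalues $0$ and $-1$. Now apply Lemma~\ref{lem:BB}.
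\end{proof}

We call this solution of \eqref{eq:ODE} the \emph{$\alpha$-solution}. Next we follow it up to the middle of the sector.

\begin{proposition}\label{prop:global}
Let $\alpha\in(0,\pi/3)$. The $\alpha$-solution extends, with $|E|<\pi/2$, to a neighbourhood of an interval $[0,T]$, where $0<T\leq\pi/6$. Moreover $s>0$ on $[0,T)$, $y>0$ on $(0,T]$, and exactly one of the following holds:
\begin{enumerate}
\item[(I)] $T=\pi/6$ and $s(T)>0$;
\item[(II)] $T<\pi/6$ and $s(T)=0$;
\item[(III)] $T=\pi/6$ and $s(T)=0$.
\end{enumerate}
The parameters of type \textup{(I)} form an open set, as do those of type \textup{(II)}.
\end{proposition}

\begin{proof}
Solutions are reparametrized orbits of the smooth vector field
\[
(\dot\theta,\dot s,\dot y)=\big(\cos E,\ -2y\cos E,\ K\sin E+(2-K)s\cos E\big)
\]
on $(0,\pi/3)\times\R^2$. For small $\theta>0$, our orbit lies in
\[
\mathcal R=\{0<\theta<\pi/6,\ 0<s<\sqrt3,\ y>0,\ |E|<\pi/2\}.
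\]
In $\mathcal R$, the function $\theta$ increases and $s$ decreases. At points of $\overline{\mathcal R}$ with $\theta>0$ we observe the following.
\begin{enumerate}
\item[(a)] If $s>0$ and $y=0$, then $E=4\arctan s\in(0,\pi/2]$, so $\dot y=\sin E+s\cos E>0$.
\item[(b)] If $s,y>0$ and $E=\pm\pi/2$, then $\dot E=\pm K\partial_yE$. By Lemma~\ref{lem:Ey}, $|E|$ is strictly decreasing.
\item[(c)] If $s=0$, then $\cD=1+3Y$, so $\cos E>0$. If also $y=0$, the point lies on the orbit $s=y=0$, which is disjoint from ours.
\end{enumerate}
Thus, if our orbit leaves $\mathcal R$, it first does so at a point with $y>0$, $|E|<\pi/2$, and $s=0$ or $\theta=\pi/6$. This gives the three cases.

Suppose that it never leaves $\mathcal R$. The orbit through a forward limit point would lie in $\overline{\mathcal R}$ and have constant $\theta>0$. Then $\cos E$ would vanish along it, contradicting (a)--(c). So there is no limit point, and $y\to\infty$.

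From \eqref{eq:E} we compute
\[
E'=y'\,\partial_yE+y\Big(\sum_{j=0}^2\frac{c_j^2-1}{1+\lambda_j^2}-\frac2{1+\sigma}\Big).
\]
Since $Yc_j^2=(s-\lambda_j)^2\leq(1+\sigma)(1+\lambda_j^2)$ and $\sigma<3$, the bracket is at most $12/Y-1/2$. This is negative once $y\geq5$. If $E\geq\pi/3$, then $y'=K(\tan E-s)+2s>0$, and so $E'<0$ when $y\geq 5$. It follows that $E$ eventually stays below a constant smaller than $\pi/2$. Then \eqref{eq:ODE} gives $(\log y)'\leq Cy$ for some constant $C$. But $\int y\,d\theta\leq\sqrt3/2$, so $y$ is bounded. This is a contradiction.

Openness follows from continuous dependence on $\alpha$. In case (II) we also use $s'(T)<0$.
\end{proof}

\subsection{The meridian}
One solution can be written down.

\begin{proposition}\label{prop:meridian}
For $\alpha=\pi/5$ and $s_0=\tan(\pi/5)$, the $\alpha$-solution is
\[
s=s_0\cos^2\theta-s_0^{-1}\sin^2\theta.
\]
It is of type \textup{(I)} and concave on $[0,\pi/6]$.
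\end{proposition}

\begin{proof}
In the coordinates $(a,b)=(r\cos\theta,r\sin\theta)$, we have $u|_\fa=\frac12(s_0a^2-b^2/s_0)$. The Hessian on $\fa$ contributes $\alpha+(\alpha-\pi/2)$ to $\Theta(u)$. The eigenvalue $\lambda_0=-1/s_0$ contributes $\alpha-\pi/2$. For the remaining two,
\[
1+i\lambda_{1,2}=(1+is_0)\,\frac{\sqrt3\,a\mp ib/s_0}{\sqrt3\,a\pm b},
\]
so together they contribute $2\alpha$. Thus $\Theta(u)=5\alpha-\pi=0$.

The function $s$ is even and analytic in $\theta$, hence analytic in $x$ near $x=1$. It satisfies \eqref{eq:initial} because $\tan(3\pi/10)=1/s_0$. Its first zero is $\theta=\pi/5>\pi/6$, and $s''$ is a negative multiple of $\cos2\theta$.
\end{proof}

To recover the picture from the introduction, complexify $(a,b)$ and put $w=(a+ib)/(a-ib)$. The cone $\Gamma_u$ projects to the curve $w=e^{2i\theta}(1+is+y)/(1+is-y)$. The $\alpha$-solution leaves $w=1$ at the angle $5\alpha/2$ to the unit circle, and $\alpha=\pi/5$ gives the ray towards $w=\infty$.

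\section{Comparison}\label{sec:comparison}

Our aim is to find a parameter of type (III). Throughout this section,
\[
s_0=\tan\alpha,\qquad\tau=s_0^2,\qquad q=\frac{cy}{s}.
\]
By \eqref{eq:ND}, we have $\cN=s(N_0-qN_1)$ and $\cD=D_0+q\sigma D_1$. For $\alpha\in[\pi/5,\pi/3)$ we have $1/2<5-2\sqrt5\leq\tau<3$.

We say that a solution of type (I) \emph{lies above its chord} if
\begin{equation}\label{eq:chord}
s(\theta)\geq s_0(1-6\theta/\pi)\qquad\text{on }[0,\pi/6].
\end{equation}
In that case $c=\tan(\pi/2-3\theta)\leq\tan(\pi s/2s_0)$, and \eqref{eq:trig} yields
\begin{equation}\label{eq:q}
0\leq q\leq\frac{\pi s_0\,y}{2(\tau-\sigma)}\qquad\text{on }(0,\pi/6].
\end{equation}

\subsection{Comparison with the chord}

\begin{proposition}\label{prop:chord}
Suppose that every $\alpha\in[\pi/5,\pi/3)$ is of type \textup{(I)}. Then all of these solutions lie above their chords.
\end{proposition}

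\begin{proof}
The set of parameters satisfying \eqref{eq:chord} is closed, and it contains $\pi/5$ by Proposition~\ref{prop:meridian}. We show that it is open.

Let $\alpha$ satisfy \eqref{eq:chord}, and put $d=s-s_0(1-6\theta/\pi)$. Then $d(0)=0$, $d'(0)>0$ and $d(\pi/6)>0$. It is enough to show that $d$ has no zero in $(0,\pi/6)$. Indeed, $d/\theta$ is then positive on $[0,\pi/6]$, and this persists for nearby parameters.

At an interior zero we would have $d'=0$ and $d''\geq0$. This means $y=3s_0/\pi$ and $y'\leq0$. In particular $0.9\,\tau<Y<\tau$. With $\rho=\sigma/\tau\in(0,1)$, the bound \eqref{eq:q} becomes
\begin{equation}\label{eq:q2}
0<q\leq\frac{3}{2(1-\rho)}.
\end{equation}
Using $Y>0.9\,\sigma$ and $\sigma<3$, we find
\[
0<5+0.8\,\sigma-0.17\,\sigma^2\leq N_0\leq5+12Y+3Y^2.
\]
Consequently,
\begin{equation}\label{eq:concave}
\begin{split}
2(1-\rho)N_0-3N_1\geq{}&1+34\sigma-7\sigma^2+12Y+4Y\sigma+3Y^2\\
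&-2\rho(5+12Y+3Y^2).
\end{split}
\end{equation}
For fixed $\tau$ and $Y$, and with $\sigma=\rho\tau$, the right-hand side is concave in $\rho$. It is positive at $\rho=0$. At $\rho=1$ it equals
\[
-9+22\tau-6\tau^2+12(\tau-Y)+(\tau-Y)(3Y-\tau).
\]
The last two terms are positive. The concave function $-9+22\tau-6\tau^2$ takes the values $1/2$ and $3$ at $\tau=1/2$ and $\tau=3$. Hence the right-hand side of \eqref{eq:concave} is positive for all $\rho\in[0,1]$.

Together with \eqref{eq:q2}, this gives $qN_1<\frac23q(1-\rho)N_0\leq N_0$. Thus $\cN>0$ and $y'>0$, a contradiction.
\end{proof}

\subsection{Comparison for steep initial data}
As $\alpha\to\pi/3$, the initial slope $y'(0)$ tends to infinity. We show that $s$ then decreases too quickly to be of type (I) and lie above its chord.

\begin{proposition}\label{prop:steep}
If $\alpha<\pi/3$ is sufficiently close to $\pi/3$, then the $\alpha$-solution is not a solution of type \textup{(I)} lying above its chord.
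\end{proposition}

\begin{proof}
Put $t=3-\sigma$, $\delta=3-\tau$ and $R=\sqrt{6t}$. We compare $Y$ with $R$. In terms of $t$,
\begin{align*}
N_0&=t^2+4t-16+4Yt+3Y^2,&D_0&=t^2-8+3Y(t-2),\\
N_1&=3t^2-24+4Y(t-2)+Y^2,&D_1&=3t+Y.
\end{align*}
Since $t'=4sy$, we obtain
\begin{equation}\label{eq:YR}
(Y-R)'=\frac{2sy}{R\,\cD}\,(U-qW),
\end{equation}
where $U=RN_0-6D_0$ and $W=RN_1+6(3-t)D_1$. These are continuous functions of $(t,Y)$ which do not depend on $\alpha$.

\smallskip
\noindent\emph{Step 1: small $t$.} Let $0\leq Y\leq R$ and $0<t\leq2$. Then
\[
W\leq R\,(-6+3t^2+6t+9R),
\]
and $U\to48$ uniformly as $t\to0$. Fix $t_0\in(0,1)$ such that
\begin{equation}\label{eq:small}
U>0>W\qquad\text{for }0<t\leq t_0,\quad0\leq Y\leq R.
\end{equation}

\smallskip
\noindent\emph{Step 2: the remaining range.} On the curve $Y=R$, substituting $R^2=6t$ gives
\[
U=R(t^2+4t+20)+18t^2+48>0,\qquad W=R(3t^2-6)+6t(t+1).
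\]
Therefore
\[
U-\frac6tW=R\Big(t^2-14t+20+\frac{36}t\Big)+\big(18(t-1)^2-6\big).
\]
The first bracket decreases on $(0,3]$. It equals $14$ at $t=2$ and $-1$ at $t=3$. The whole expression is positive on $(0,3]$:
\begin{itemize}
\item for $t\leq1/3$, both brackets are positive;
\item for $1/3\leq t\leq2$, it is at least $14\sqrt2-6$;
\item for $2\leq t\leq3$, it is at least $12-\sqrt{18}$.
\end{itemize}
By compactness, there is $\eta>0$ such that
\begin{equation}\label{eq:large}
U>0\quad\text{and}\quad U>\frac6tW\qquad\text{for }t_0\leq t\leq3,\quad R-\eta\leq Y\leq R.
\end{equation}

\smallskip
\noindent\emph{Step 3: a lower bound for $y$.} Consider a solution of type (I) lying above its chord, with $\delta\leq t_0/20$ and $\sqrt{6\delta}\leq\eta$. We claim that
\begin{equation}\label{eq:barrier}
Y\geq\sqrt{6t}-\sqrt{6\delta}\qquad\text{on }[0,\pi/6].
\end{equation}
Equality holds at $\theta=0$. By \eqref{eq:YR} and \eqref{eq:small}, the inequality is strict for small $\theta>0$.

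Suppose that equality occurs again for the first time at some $\theta>0$. There $(Y-R)'\leq0$. If $t\leq t_0$, this contradicts \eqref{eq:YR} and \eqref{eq:small}. If $t\geq t_0$, then $\tau-\sigma=t-\delta\geq0.95\,t$ and $y\leq18^{1/4}$. So \eqref{eq:q} gives
\[
0\leq q\leq\frac{\pi\sqrt3\cdot18^{1/4}}{1.9\,t}<\frac6t.
\]
By \eqref{eq:large}, we get $U-qW>0$, which again contradicts \eqref{eq:YR}. This proves \eqref{eq:barrier}.

\smallskip
\noindent\emph{Step 4: the length of the interval.} We have $d\theta=-ds/(2y)$ and $s(\pi/6)>0$. Substituting $s=s_0\nu$ and using \eqref{eq:barrier} gives
\[
\frac\pi6\leq\frac{s_0}2\int_0^1\Big(\sqrt{6\delta+6\tau(1-\nu^2)}-\sqrt{6\delta}\Big)^{-1/2}d\nu.
\]
For $\tau\geq2$, the integrand is at most $(1-\nu^2)^{-1/2}$. By dominated convergence and \eqref{eq:trig}, the limit of the right-hand side as $\delta\to0$ is
\[
2^{-5/4}\int_0^1(1-\nu^2)^{-1/4}d\nu
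=2^{-5/4}\int_0^{\pi/2}\sqrt{\cos\varphi}\,d\varphi
\leq2^{-5/4}\,\frac{\pi^2}8<0.52<\frac\pi6.
\]
Hence no such solution exists for small $\delta$.
\end{proof}

\subsection{Proof of Theorem A}
Suppose that no $\alpha\in[\pi/5,\pi/3)$ is of type (III). By Proposition~\ref{prop:global}, this interval is the disjoint union of the open sets of types (I) and (II). By Proposition~\ref{prop:meridian}, every parameter is then of type (I). Proposition~\ref{prop:chord} shows that all of these solutions lie above their chords, contradicting Proposition~\ref{prop:steep}. So we can fix a parameter of type (III).

Write its solution as $s=h(x)$ with $x=\cos3\theta$. By Propositions~\ref{prop:local} and~\ref{prop:global}, the function $h$ is analytic on a neighbourhood of $[0,1]$. It satisfies $h(0)=0$ and $h(1)>0$.

The substitution $(x,s,g)\mapsto(-x,-s,g)$ preserves $\cD$ and changes the sign of $\cN$, so it preserves the system \eqref{eq:x}. This system is regular at $x=0$, $s=0$. By uniqueness, $h$ is odd near $0$. It therefore extends to an odd analytic function on a neighbourhood of $[-1,1]$. Define
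\[
u(X)=\frac12|X|^2\,h\Big(\frac{3\sqrt6\,\det X}{|X|^3}\Big),\qquad u(0)=0.
\]
This function is $\SO(3)$-invariant, positively homogeneous of degree two, odd, non-zero, and real-analytic away from $0$.

By Proposition~\ref{prop:ODE} and invariance, $\Theta(u)=0$ on the orbits with $0<\theta\leq\pi/6$. Since $u$ is odd, so is $\Theta(u)$. Hence $\Theta(u)$ also vanishes on the negatives of these orbits, which are those with $\pi/6\leq\theta<\pi/3$. By continuity, $\Theta(u)=0$ on $\R^5\setminus\{0\}$.

The Hessian is homogeneous of degree zero, hence bounded, so $\nabla u$ is Lipschitz. If $u$ were twice differentiable at $0$, homogeneity would force it to be a quadratic form. It would then be both even and odd, hence zero. Thus $\Gamma_u$ is a non-flat cone, singular only at the origin. \qed

\subsection{Proof of Theorem B}
Let $u$ be as in Theorem~\ref{thm:A}. Put $\Lambda=\sup\|D^2u\|$ and $\delta_0=5\arctan(1/\Lambda)$. Every phase in the stated range can be written as
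\[
\Theta=5\varphi+\varphi_6+\dots+\varphi_n,\qquad|5\varphi|<\delta_0,\quad|\varphi_k|<\pi/2.
\]
With $u_\varphi$ from Lemma~\ref{lem:rotation}, set
\[
v(X,x_6,\dots,x_n)=u_\varphi(X)+\frac12\sum_{k=6}^nx_k^2\tan\varphi_k.
\]
Then $v$ is homogeneous of degree two, has Lipschitz gradient, and solves \eqref{eq:SL} classically where $X\neq0$. It is not twice differentiable at any point with $X=0$, because $e^{i\varphi}\Gamma_u$ is not a linear subspace.

Suppose that a smooth function $\psi$ touches $v$ from above at a point $p$. By Jensen's lemma \cite[Lemma~A.3]{CIL92}, there are points $p_k\to p$ outside the null set $\{X=0\}$ with $D^2v(p_k)\leq D^2\psi(p)+o(1)$. The left-hand side of \eqref{eq:SL} is continuous and monotone in the Hessian, so $\Theta(\psi)(p)\geq\Theta$. The same argument applies from below. Thus $v$ is a viscosity solution.

For $n=5$, the restriction of $v$ to the unit sphere is real-analytic. Continuous viscosity solutions of \eqref{eq:SL} on a ball are determined by their boundary values, by Harvey--Lawson \cite{HL09}. \qed

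\medskip
We have not constructed a \emph{smooth} solution asymptotic to the cone. The corresponding Bernstein problem is therefore not settled here.

\begin{question}
Is the function $u$ in Theorem~\ref{thm:A} the blow-down of a smooth entire solution of \eqref{eq:SL} with bounded Hessian?
\end{question}

\begin{thebibliography}{99}

\bibitem{BP26} J.~Brendel and A.~Piccirilli, \emph{On Lagrangians of Oakley--Usher type}, arXiv:2607.15136.

\bibitem{CIL92} M.~Crandall, H.~Ishii and P.-L.~Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{HNY03} Q.~Han, N.~Nadirashvili and Y.~Yuan, \emph{Linearity of homogeneous order-one solutions to elliptic equations in dimension three}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{HL82} R.~Harvey and H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).

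\bibitem{HL09} R.~Harvey and H.~B.~Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{Has04} M.~Haskins, \emph{Special Lagrangian cones}, Amer. J. Math. 126 (2004).

\bibitem{HK12} M.~Haskins and N.~Kapouleas, \emph{Closed twisted products and $\SO(p)\times\SO(q)$-invariant special Lagrangian cones}, Comm. Anal. Geom. 20 (2012).

\bibitem{Hsi83} W.-Y.~Hsiang, \emph{Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. 118 (1983).

\bibitem{Joy02} D.~Joyce, \emph{Special Lagrangian $m$-folds in $\C^m$ with symmetries}, Duke Math. J. 115 (2002).

\bibitem{LO77} H.~B.~Lawson and R.~Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977).

\bibitem{MS24} C.~Mooney and O.~Savin, \emph{Non $C^1$ solutions to the special Lagrangian equation}, Duke Math. J. 173 (2024).

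\bibitem{NTV12} N.~Nadirashvili, V.~Tkachev and S.~Vl\u{a}du\c{t}, \emph{A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012).

\bibitem{NV10} N.~Nadirashvili and S.~Vl\u{a}du\c{t}, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).

\bibitem{NV13} N.~Nadirashvili and S.~Vl\u{a}du\c{t}, \emph{Homogeneous solutions of fully nonlinear elliptic equations in four dimensions}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{WY13} D.~Wang and Y.~Yuan, \emph{Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}, Amer. J. Math. 135 (2013).

\bibitem{WY14} D.~Wang and Y.~Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. 136 (2014).

\bibitem{Yua01} Y.~Yuan, \emph{A priori estimates for solutions of fully nonlinear special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 18 (2001).

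\bibitem{Yua20} Y.~Yuan, \emph{Special Lagrangian equations}, in: Geometric Analysis, Progr. Math. 333, Birkh\"auser, 2020.

\end{thebibliography}

\end{document}
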